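\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Fill}{\mathrm{Fill}}
\newcommand{\Is}{\mathrm{Iso}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\Restate}[2]{\medskip\par\noindent{\bf #1} {\it #2}\par\medskip}
\newcommand{\Step}[1]{\medskip\par\noindent{\bf Step #1.}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Isoperimetry for automorphism groups of free groups]{Higher dimensional isoperimetry for automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F65; Secondary 20F28, 20F69, 20E05}
\keywords{free group, Outer space, isoperimetric function, rank}

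\begin{abstract}
We study the higher dimensional filling functions of $\Out(F_n)$ and $\Aut(F_n)$. For every $k$ we determine the filling function of $k$--cycles as soon as $n\geq 2k+1$: it is exponential in the $k$--th root of the volume. We also prove that exponential growth stops before the rank is reached. For every $n\geq 3$, cycles of dimension one less than the rank have polynomial fillings, of degree at most five in the volume.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns \emph{higher dimensional filling functions}, the quasi-isometry invariants that extend the Dehn function from loops to cycles of any dimension. For groups related to non-positive curvature these functions tend to change type at a few critical dimensions, and locating the changes is one way to measure rank.

Let a group act properly and cocompactly on a contractible complex. We write $\Fill_k(x)$ for the volume needed to fill the integral $k$--cycles of volume at most $x^k$, and $\Is_k(x)$ for the analogous function for spheres and balls. With this normalization a Euclidean inequality reads $x^{k+1}$ and a linear one reads $x^k$. The two functions are equivalent when $k\geq3$.

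Three families of groups are traditionally studied side by side: arithmetic groups, mapping class groups, and automorphism groups of free groups. For $\mathrm{SL}_n(\Z)$, Leuzinger and Young proved that $\Fill_k$ is Euclidean for $k<n-2$ and exponential for $k=n-2$ \cite{LY}. For mapping class groups, Behrstock and Dru\c tu proved that $\Is_k$ is Euclidean below the rank and sub-Euclidean from the rank on \cite{BD}. In $CAT(0)$--spaces of finite asymptotic Nagata dimension, fillings are now known to be linear from the rank on \cite{Pet}.

Much less is known about the third family. The \emph{rank} $d$ is $2n-3$ for $\Out(F_n)$ and $2n-2$ for $\Aut(F_n)$. It is both the largest rank of an abelian subgroup and the dimension of a cocompact contractible complex \cite{CV,Hat}, so fillings are linear for $k\geq d$. For $n\geq3$ the Dehn function is exponential. The upper bound comes from the combing of Hatcher and Vogtmann \cite{HV}, and the lower bound is due to Bridson and Vogtmann for $n=3$ \cite{BV95} and to Handel--Mosher and Bridson--Vogtmann in general \cite{HM,BV12}. Bridson and Vogtmann asked for the higher dimensional isoperimetric functions in \cite{BV06}. To our knowledge, for no $k$ with $2\leq k<d$ was it known whether the growth is polynomial or exponential.

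Our first result answers their question in a stable range.

\Restate{Theorem \ref{thm:stable}.}{Let $G$ be $\Out(F_n)$ or $\Aut(F_n)$. For every $k\geq1$ we have $\Fill_k(x)\preceq e^x$. If $n\geq 2k+1$ then $\Fill_k(x)\asymp e^x$, and if in addition $k\neq2$ then $\Is_k(x)\asymp e^x$.}

The relations $\preceq$ and $\asymp$ are defined in Section~\ref{sec:general}. Thus, for fixed $k$ and large $n$, the function is exponential for $\Out(F_n)$, while it is Euclidean for $\mathrm{SL}_n(\Z)$. The upper bound is exponential in the $k$--th root of the volume. A combing alone gives a bound exponential in the diameter, which may be as large as the volume.

One might now expect exponential growth all the way up to the rank. Our second result shows that this is false for every $n\geq 3$.

\Restate{Theorems \ref{thm:out} and \ref{thm:aut}.}{Let $n\geq3$, let $G$ be $\Out(F_n)$ or $\Aut(F_n)$, and let $d$ be its rank. Every $(d-1)$--cycle of volume $V$ bounds a chain of volume $O(V^5)$. Consequently
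$$x^{d}\ \preceq\ \Is_{d-1}(x)\ \preceq\ \Fill_{d-1}(x)\ \preceq\ x^{5(d-1)}.$$}

These groups therefore have at least two phase transitions: from exponential to polynomial growth, strictly below the rank, and from superlinear to linear growth, at the rank. For $\Out(F_3)$ every dimension is accounted for. Loops need exponential area, $2$--spheres bound polynomial volume, and all further functions are linear.

The answer to the question of Bridson and Vogtmann remains incomplete. We do not decide the dimensions $(n-1)/2<k<d-1$, the exact degree for $k=d-1$, or the spherical function $\Is_2$ when $d>3$.

\medskip

The polynomial bound does not come from polynomial bounds for stabilizers, as in the combination theorem of \cite{SW}, because stabilizers of free splittings have exponential Dehn functions. We show instead that a top dimensional chain casts no larger a shadow than its boundary, under each of a family of projections to complexes of one dimension less. Two shadows determine a rose with a prescribed petal, and polynomially many petals suffice for the whole chain. The resulting count is in the spirit of the Loomis--Whitney inequality.

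Several ingredients are adapted from earlier work. Our homotopy is a version of Stallings folding \cite{Sta} and of Hatcher's surgery flow \cite{Hat,HV}, organized by a tree decomposition similar to Guirardel's core \cite{Gui}. The projections are variants of the retractions in \cite{HM}. The area estimate in Section~\ref{sec:lower} goes back to \cite{ECHLPT,BV95}, and Young used products of loops to obtain large homological filling functions \cite{You}. Lemma~\ref{lem:width} is a discrete form of Guth's width inequality \cite{Guth}, proved by Papasoglu's method \cite{Pap}.

\medskip

The paper is organized as follows. Section~\ref{sec:prelim} fixes terminology and constructs the folding homotopy. Section~\ref{sec:stable} treats the stable range. Sections~\ref{sec:out} and~\ref{sec:aut} prove the polynomial bounds for $\Out(F_n)$ and $\Aut(F_n)$ respectively.

\section{Preliminaries}\label{sec:prelim}

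\subsection{General terminology}\label{sec:general}

When comparing filling functions in dimension $k$, we write $f\preceq g$ if $f(x)\leq Cg(Cx+C)+Cx^k+C$ for some $C$, and $f\asymp g$ if this holds in both directions. In the proofs, $C$ denotes a constant depending only on $n$ and $k$, which may change from one occurrence to the next. The word \emph{bounded} refers to such a constant.

Chains are finite and have integer coefficients. The \emph{volume} $\|Z\|$ of a chain is the sum of the absolute values of its coefficients, and $\supp Z$ is the smallest subcomplex carrying it. Distances between vertices are measured in the $1$--skeleton.

We identify a poset with its order complex. An order preserving map is simplicial, so it increases neither distances nor volumes. If $\phi\leq\psi$ are order preserving, the prism operator
$$P_{\phi,\psi}(z_0,\dots,z_k)=\sum_i(-1)^i(\phi z_0,\dots,\phi z_i,\psi z_i,\dots,\psi z_k),$$
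in which tuples with a repetition count as zero, satisfies $\partial P_{\phi,\psi}+P_{\phi,\psi}\partial=\psi-\phi$. It vanishes on every simplex on which $\phi=\psi$.

\subsection{Higher dimensional filling functions}\label{sec:filling}

Let $G$ act properly and cocompactly on a contractible cell complex $X$. Then $\Fill_k(x)$ is the supremum, over $k$--cycles $Z$ with $\|Z\|\leq x^k$, of the least $\|W\|$ with $\partial W=Z$. The function $\Is_k$ is defined in the same way with cellular maps of spheres and balls, counting non-collapsed cells. Up to $\asymp$, both depend only on $G$. Moreover $\Is_2\preceq\Fill_2$, and $\Is_k\asymp\Fill_k$ for $k\geq3$. For these facts see \cite{AWP,You}.

If $\dim X=d$ then $X$ has no nonzero $d$--cycle, so each $(d-1)$--cycle has exactly one filling.

\begin{lem}\label{lem:flat}
If $\dim X=d\geq2$ and $G$ contains $\Z^d$, then $\Is_{d-1}(x)\succeq x^d$ and $\Fill_{d-1}(x)\succeq x^d$.
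\end{lem}

\begin{proof}
The subgroup $\Z^d$ acts freely. Choose an equivariant cellular map $\R^d\to X$. The image of the fundamental class is a nonzero periodic cycle, because $X/\Z^d$ is homotopy equivalent to a torus. The image of a cube of side $x$ agrees with this cycle on at least a fixed multiple of $x^d$ cells of its support, once $x$ is large. It is the only filling of its boundary, a sphere of volume $O(x^{d-1})$.
\end{proof}

\subsection{Free groups and spines}\label{sec:spines}

Let $A$ be a free group of rank $m\geq2$. An \emph{$A$--tree} is a simplicial tree with a free cocompact action of $A$. Its edges have length one, and its ends are identified with $\partial A$. A \emph{collapse} is an equivariant map between $A$--trees that contracts each component of an invariant forest to a point.

Let $K_j(A)$ be the set of isomorphism classes of minimal $A$--trees with $j$ marked vertices, in which every vertex of valence two is a translate of a marked one. Put $z\geq z'$ if $z$ collapses onto $z'$. This poset is connected, locally finite, and of dimension $2m-3+j$. The collapses between its elements have fibers of bounded size. Its minimal elements are the \emph{roses}, whose trees are Cayley trees of bases. A \emph{petal} is an orbit of edges of a rose.

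Any $A$--tree with $j$ marked vertices has a \emph{reduction} in $K_j(A)$: pass to the minimal subtree, project the marked vertices to it, and erase the superfluous vertices of valence two. A collapse induces an inequality between reductions.

From now on $F=F_n$ with $n\geq3$, and
$$K=K_0(F),\qquad K_1=K_1(F).$$
These are the spines of Outer space and of its pointed version, with separating edges allowed. They are contractible, and $\Out(F)$ and $\Aut(F)$ respectively act on them properly and cocompactly \cite{CV,Hat}. The automorphisms $a_i\mapsto a_1a_i$ and $a_i\mapsto a_ia_1$, for $i\geq2$, generate free abelian subgroups of ranks $\dim K$ and $\dim K_1$ in the two groups.

A collapse sends geodesics onto geodesics. It therefore respects the following constructions: the minimal subtree $T_B$ of a nontrivial finitely generated subgroup $B$, the projection to $T_B$ of a vertex or of an end outside $\partial B$, and the median of three distinct ends. In particular, marking the median of three fixed ends defines an order preserving section $b\colon K\to K_1$ of the forgetful map $q\colon K_1\to K$.

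An edge of a minimal $F$--tree partitions $\partial F$ into two sets. We call the orbit of this partition the \emph{splitting} defined by the edge.

\subsection{A folding homotopy}\label{sec:fold}

Fix a decomposition $F=A_1*\dots*A_m$ into $m\geq2$ nontrivial factors. Let $S$ be the tree whose vertices are the elements $g\in F$ and the cosets $gA_i$, with $g$ joined to each $gA_i$. The group $F$ permutes its edges freely, with orbit representatives $e_i=(1,A_i)$.

Let $T$ be a minimal $F$--tree with a marked vertex $p$. Put $D_g=\{gp\}$, and let $D_{gA_i}$ be the convex hull of $gA_ip$. The subtrees $D_v$ cover $T$, by minimality, and each point $y$ lies in finitely many of them. Let $S(y)\subset S$ be the finite subtree spanned by the corresponding vertices $v$. For vertices $v$ and edges $e$ of $S$ define
$$E_v=\{y: v\in S(y)\},\qquad E_e=\{y: e\subset S(y)\}.$$
For each half-tree $H$ of $S$, the union $D_H=\bigcup_{v\in H}D_v$ is a subtree of $T$. We have $E_v=\bigcap_{H\ni v}D_H$. If $e=(v,v')$ separates the half-trees $H$ and $H'$, then $E_e=D_H\cap D_{H'}=E_v\cap E_{v'}$. Hence all these sets are subtrees. Each $E_e$ is finite, since the pairs $(y,e)$ with $y$ a vertex of $E_e$ form finitely many orbits.

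A \emph{gluing} $\Xi$ is a choice of subtrees $\Xi_i\subset E_{e_i}$ containing $p$. Let $T(\Xi)$ be the disjoint union of the \emph{pieces} $E_v$, with $E_g$ and $E_{gA_i}$ identified along $g\Xi_i$, and mark the point $p\in E_1$. The pieces are glued along nonempty subtrees in the pattern of $S$, so $T(\Xi)$ is a tree. It is an $F$--tree, and it maps to $T$ injectively on each piece. For the largest gluing, $T(\Xi)=T$, because each $S(y)$ is connected. For the smallest gluing, $T(\Xi)$ contains the \emph{wedge} $D$, obtained by joining the $D_v$ at the points $gp$. Thus $D$ maps to every $T(\Xi)$.

We now fix the order in which edges are glued. Enumerate $F=\{g_1,g_2,\dots\}$. For $z=(T,p)\in K_1$, give each edge $\epsilon$ of $T$ the \emph{weight}
$$\mu(\epsilon)=\sum\{3^{-j}:\ \epsilon\subset[p,g_jp]\}\in(0,1).$$
Distinct edges separate $p$ from distinct nonempty subsets of $Fp$, so they have distinct weights. Weights decrease along geodesics leaving $p$. An edge that survives a collapse keeps its weight.

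For $0<r\leq1$ we use three gluings. In $\Xi_r^-$, the tree $\Xi_i$ consists of $p$ and the edges of $E_{e_i}$ of weight greater than $r$. If $E_{e_i}$ has an edge of weight $r$, then $\Xi_r^+$ adds that edge. The gluing $\Xi_r^\circ$ adds only its half nearer to $p$, after its orbit has been subdivided. Let
$$\Phi_r^-(z),\quad \Phi_r^+(z),\quad \Phi_r^\circ(z)\ \in K_1$$
be the reductions of the three trees. Finally, let $\Pi(z)$ be the wedge of the graphs $T_{A_i}/A_i$, joined at the projections of $p$.

\begin{lem}\label{lem:homotopy}
The maps $\Pi$, $\Phi_r^\pm$ and $\Phi_r^\circ$ preserve order, and satisfy $\Pi\leq\Phi_1^+$ and $\Phi_r^\pm\leq\Phi_r^\circ$. The operator
$$h=P_{\Pi,\Phi_1^+}+\sum_r\big(P_{\Phi_r^-,\Phi_r^\circ}-P_{\Phi_r^+,\Phi_r^\circ}\big)$$
on chains of $K_1$ is well defined, and $\partial h+h\partial=1-\Pi$.
\end{lem}

\begin{proof}
Let $c\colon(T,p)\to(T',p')$ be a collapse of minimal $F$--trees, possibly with extra vertices of valence two. Then $c(D_H)=D'_H$. The fibers of $c$ are finite trees, so the Helly property of subtrees gives $c(E_v)=E'_v$ and $c(E_e)=E'_e$. Suppose that two gluings satisfy $c(\Xi_i)=\Xi_i'$. An edge not contracted by $c$ lies in $E_v$, or in $g\Xi_i$, exactly when its image lies in the corresponding subtree of $T'$. So the induced surjection $T(\Xi)\to T'(\Xi')$ contracts some edges and is injective on the others. Such a map of trees is a collapse.

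Since collapses preserve weights, it follows that $\Phi^\pm_r$ and $\Phi^\circ_r$ preserve order. Next subdivide the orbit of the edge of weight $r$, and let $c$ contract the orbit of its near half, or of its far half. This takes $\Xi_r^\circ$ to $\Xi_r^-$, or to $\Xi_r^+$, and proves $\Phi_r^\pm\leq\Phi_r^\circ$. The map $\Pi$ preserves order by Section~\ref{sec:spines}. The point $\Phi_1^+(z)$ is the reduction of $D$, and contracting the orbits of the segments from $p$ to the $T_{A_i}$ gives $\Pi(z)$.

For a given simplex, only finitely many $r$ occur as weights in the trees $E_{e_i}$ of its vertices. For all other $r$ the three maps agree on the simplex, and for small $r$ they are the identity on it. The sum is therefore finite, and $\partial h+h\partial$ telescopes.
\end{proof}

A rose $o\in K_1$ determines a basis $a_1,\dots,a_n$, read at its marked vertex. Let $h_o$ be the homotopy for the factors $A_i=\langle a_i\rangle$. In this case $\Pi$ is the constant map $o$. Define the \emph{size} of $z=(T,p)$ by
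$$|z|_o=\sum_i\dist_T(p,a_ip).$$

\begin{lem}\label{lem:size}
Let $o,o'\in K_1$ be roses, and let the maps $\Phi$ be those of $o$.
\begin{enumerate}
\item $|z|_o\leq ne^{C\dist(z,o)}$ and $|z|_{o'}\leq|o|_{o'}|z|_o$.
\item If the vertices of a simplex $\sigma$ have size at most $L$, then $\|h_o\sigma\|\leq CL$, and the vertices of $\supp h_o\sigma$ have size at most $2L$.
\item For each $z$ there is a set of at most $1+\log_2|z|_o$ splittings such that every tree $q\Phi_r^+(z)$ has an edge defining one of them.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Collapses have bounded fibers, so adjacent vertices have comparable sizes. For the second inequality, write the basis of $o'$ in the basis of $o$.

(2) The wedge $D$ has at most $|z|_o$ orbits of edges. If its image in $T(\Xi_r^-)$ embeds in $T(\Xi_r^+)$, then the three points $\Phi_r^\pm(z)$, $\Phi_r^\circ(z)$ coincide. Otherwise two edges are folded, and the number of orbits in the image drops. So at most $CL$ prisms contribute to $h_o\sigma$. The distance from $p$ to $a_ip$ is the same in $D$ as in $T$, and passing to a reduction of $T(\Xi)$ does not increase it, apart from the subdivision in $\Xi_r^\circ$.

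(3) Let $M_r$ be the minimal subtree of $T(\Xi_r^+)$, with no vertices erased, and let $\nu(r)\leq|z|_o$ be its number of orbits of edges. For $r'<r$ the image of $M_r$ contains $M_{r'}$, so $\nu(r')\leq\nu(r)$. Suppose that $\nu(r')>\nu(r)/2$. Then some edge $\epsilon$ of $M_{r'}$ has exactly one preimage in $M_r$, and hence exactly one in each $M_{r''}$ with $r'\leq r''\leq r$. The two sides of this preimage map to the two sides of $\epsilon$, so it defines the same splitting as $\epsilon$. One splitting thus suffices for each value of $\lfloor\log_2\nu(r)\rfloor$.
\end{proof}

\section{Higher dimensional filling in the stable range}\label{sec:stable}

\begin{thm}\label{thm:stable}
Let $G$ be $\Out(F_n)$ or $\Aut(F_n)$. For every $k\geq1$ we have $\Fill_k(x)\preceq e^x$. If $n\geq 2k+1$ then $\Fill_k(x)\asymp e^x$, and if in addition $k\neq2$ then $\Is_k(x)\asymp e^x$.
\end{thm}

For $k=1$ the last assertion is the known Dehn function, and for $k\geq3$ it follows from the assertion about $\Fill_k$. Since $qb$ is the identity, $K$ is a simplicial retract of $K_1$. It is therefore enough to prove the upper bound in $K_1$ and the lower bound in $K$.

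\subsection{The upper bound}

\begin{lem}\label{lem:width}
Let $Z$ be a $k$--cycle of volume $V$ in a simplicial complex. Put $s=\lfloor V^{1/k}\rfloor+1$ and $L=1+k(s+1)$. There is a map $\psi$ from simplices of $\supp Z$ to vertices, with $\dist(\psi\sigma,\sigma)\leq2L$, that takes at most $k$ values on every nested family of simplices.
\end{lem}

\begin{proof}
Consider partitions of the vertices of $\supp Z$ into classes of diameter at most $2L$. A partition \emph{cuts} a simplex that lies in no class. Let $\mathcal C_0$ be the set of $k$--simplices of $\supp Z$. For $j=1,\dots,k$, choose a partition $\mathcal P_j$ cutting as few members of $\mathcal C_{j-1}$ as possible, and let $\mathcal C_j$ be the set of members that it cuts. Let $N_j(r)$ be the largest number of members of $\mathcal C_j$ in a closed ball of radius $r$.

A ball $B$ of integer radius at most $L$ can be made into a new class. By minimality, the number of members of $\mathcal C_j$ inside $B$ is at most the number of members of $\mathcal C_{j-1}$ with vertices both inside and outside $B$. For a fixed center, a simplex is of the latter kind for at most one radius. Summing over the radii $r+1,\dots,r+s\leq L$ gives
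$$sN_j(r)\leq N_{j-1}(r+s+1).$$
Hence $s^kN_k(1)\leq V<s^k$, and $\mathcal C_k$ is empty.

Every simplex $\sigma$ of $\supp Z$ therefore lies in a class of some $\mathcal P_j$. Take the least such $j$, and let $\psi\sigma$ be a vertex chosen once and for all in that class. Nested simplices with the same $j$ have the same image.
\end{proof}

\begin{proof}[Proof of the upper bound]
Let $\Delta$ be the full simplex on the vertices of $K_1$, with its oriented chains. We define a chain map $\Lambda$ from $\Delta$ to $K_1$ by induction on dimension. If $\sigma$ is a simplex of $K_1$, put $\Lambda\sigma=\sigma$. Otherwise choose a rose $o$ below a vertex of $\sigma$ and put $\Lambda\sigma=h_o\Lambda\partial\sigma$.

Suppose that $\sigma$ has dimension at most $k+1$ and diameter at most $R\geq1$. By parts (1) and (2) of Lemma~\ref{lem:size} and induction on dimension, $\|\Lambda\sigma\|\leq e^{CR}$, and the vertices of $\supp\Lambda\sigma$ have size at most $e^{CR}$ with respect to every rose within $R+1$ of all the vertices of $\sigma$.

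Let $Z$ be a $k$--cycle in $K_1$ of volume $V\leq x^k$, with $x\geq1$. View the map $\psi$ of Lemma~\ref{lem:width} as a simplicial map from the barycentric subdivision of $\supp Z$ to $\Delta$. It induces a chain map $f$ that vanishes in degree $k$. Define $H\sigma$ inductively as the cone over $\sigma-f\sigma-H\partial\sigma$ from a vertex of $\sigma$. Then $Z=\partial HZ$, and $HZ$ is a sum of at most $CV$ simplices of diameter at most $Cx$. Since $\Lambda Z=Z$, the chain $\Lambda HZ$ fills $Z$. Its volume is at most $Cx^ke^{Cx}$.
\end{proof}

\subsection{The lower bound}\label{sec:lower}

We begin with loops that survive in the homology of every small subcomplex.

\begin{lem}\label{lem:loop}
Let $A$ be free of rank two. There are edge loops $\ell_N$ in $K_2(A)$, of length at most $CN$, with the following property for all large $N$. If $\ell_N$ is null-homologous over $\Q$ in a subcomplex $Y$, then $Y$ has at least $(3/2)^N$ triangles.
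\end{lem}

\begin{proof}
Let $a,a'$ be a basis, and let $\phi$ be the automorphism $a\mapsto aa'$, $a'\mapsto a$. For $g,g'\in A$, write $(j,g,g')$ for the Cayley tree of the basis $\phi^j(a),\phi^j(a')$ with marked vertices $g,g'$. Choose paths from $(0,1,1)$ to $(1,1,1)$, to $(0,a,1)$ and to $(0,1,a)$. Twisting the action by an automorphism of $A$, and translating one marked vertex, are automorphisms of $K_2(A)$. So we obtain paths of bounded length from $(j,g,g')$ to each of
$$(j+1,g,g'),\qquad (j,g\phi^j(a),g'),\qquad (j,g,g'\phi^j(a)).$$
With $w=\phi^N(a)$, let $\ell_N$ be the concatenation of $4N+4$ such paths given by
\begin{multline*}
(0,1,1)\to(N,1,1)\to(N,w,1)\to(0,w,1)\to(0,w,a)\\
\to(N,w,a)\to(N,1,a)\to(0,1,a)\to(0,1,1).
\end{multline*}

For each $z=(T,y,y')\in K_2(A)$ choose $\gamma\in A$ minimizing $\dist_T(\gamma y,y')$, and let $\Theta(z)=[\gamma]\in H_1(A;\R)=\R^2$. Extend $\Theta$ affinely over simplices. At a rose with marked vertices $g,g'$ we have $\Theta=[g']-[g]$. At any vertex a bounded distance from that rose, $\Theta$ differs from this value by a vector whose coordinates in the basis of the rose are bounded, because collapses have bounded fibers. All these bases are unimodular, and every simplex lies above a rose. Hence the image of each triangle has area at most $C$.

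For the same reason, each of the $4N+4$ paths can be straightened to a segment while changing winding numbers only on a set of area at most $C$. After straightening, $\Theta\ell_N$ is the boundary of the parallelogram spanned by $-[w]$ and $[a]$. The area of this parallelogram is the Fibonacci number $f_N$. So $\Theta\ell_N$ has nonzero winding number on a set of area at least $f_N-CN$. The images of the edges and triangles of $Y$ must cover that set, and $f_N$ grows faster than $(3/2)^N$.
\end{proof}

\begin{proof}[Proof of the lower bound]
Write $F$ as the fundamental group of a graph of groups with trivial edge groups, as follows. Take a cycle of $k$ vertices carrying free groups $A_1,\dots,A_k$ of rank two. If $n>2k+1$, insert in the cycle one more vertex, with trivial group, and attach $n-2k-1$ loops to it.

In the Bass--Serre tree, the vertex fixed by $A_i$ meets two $A_i$--orbits of edges. Choose an edge in each, and ends $\xi_i,\xi_i'\in\partial F\setminus\partial A_i$ lying beyond these edges. Given a point of $K_2(A_i)$ for each $i$, replace that vertex, equivariantly, by the given tree, and attach the two edges at the marked vertices. This defines an order preserving map
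$$\iota\colon K_2(A_1)\times\dots\times K_2(A_k)\to K.$$
It has an order preserving left inverse $\pi=(\pi_1,\dots,\pi_k)$, where $\pi_i(T)$ is the reduction of $T_{A_i}$ marked by the projections of $\xi_i$ and $\xi_i'$.

The cross product $\zeta=\ell_N\times\dots\times\ell_N$ is a $k$--cycle of volume at most $CN^k$. Suppose that $W$ fills $\iota\zeta$, and put $Y_i=\ell_N\cup\pi_i(\supp W)$. Then $\pi W$ fills $\zeta$ in $Y_1\times\dots\times Y_k$. By the K\"unneth formula over $\Q$, the loop $\ell_N$ is null-homologous in some $Y_i$. This complex has at most $C\|W\|$ triangles, so $C\|W\|\geq(3/2)^N$.
\end{proof}

\section{Filling below the rank in $\Out(F_n)$}\label{sec:out}

In this section and the next, $d=\dim K=2n-3$. A \emph{top chain} of $K$ is a $d$--chain. The least vertex of every $d$--simplex is a rose.

\begin{thm}\label{thm:out}
Every top chain $W$ of $K$ satisfies $\|W\|\leq C\|\partial W\|^5$.
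\end{thm}

Together with Section~\ref{sec:filling}, this gives the estimates for $\Out(F_n)$ stated in the introduction. We bound the multiplicities of $W$ and the size of its support separately.

\begin{lem}\label{lem:mult}
For every top chain $W$ and every rose $R\in K$, the part of $W$ on simplices containing $R$ has volume at most $C\|\partial W\|$.
\end{lem}

\begin{proof}
Let $a_1,\dots,a_n$ be the basis read at a vertex $w$ of $R$. Let $\T$ be the finite poset of trees with $2n$ labeled leaves and no vertex of valence two, ordered by contraction of interior edges. It is a cone of dimension $d$, whose least element is the star. Taking the convex hull of the ends $a_i^{\pm\infty}$ defines an order preserving map $\pi\colon K\to\T$. It restricts to an isomorphism on $K_{\geq R}$, because a tree above $R$ is obtained by replacing the vertex of the quotient rose with a member of $\T$.

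Suppose that $\pi(R')$ is the star, for some $R'\in K$. Then the $2n$ ends leave a vertex $w'$ of $R'$ in distinct directions. In particular the axis of each $a_i$ passes through $w'$. The equivariant map $R\to R'$ that sends $w$ to $w'$ and edges to geodesics is thus locally injective. So it is injective, and it is onto by minimality. Hence $R'=R$.

It follows that $\pi$ collapses every $d$--simplex not containing $R$. Thus $\pi W$ is a copy of the part of $W$ in question. The boundary operator is injective on $d$--chains of the finite contractible complex $\T$, so $\|\pi W\|\leq C\|\pi\partial W\|\leq C\|\partial W\|$.
\end{proof}

Let $F=A*\langle t\rangle$. For $T\in K$ let $p_t(T)$ be the projection of the end $t^{\infty}$ to $T_A$. The \emph{shadow} $\lambda_{A,t}(T)\in K_1(A)$ is the reduction of $(T_A,p_t(T))$. The map $\lambda_{A,t}$ preserves order, and its target has dimension $d-1$.

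\begin{lem}\label{lem:shadow}
Let $W$ be a top chain. Every vertex of $\supp W$ has the same shadow as some vertex of $\supp\partial W$.
\end{lem}

\begin{proof}
Use the homotopy $h$ of the decomposition $A*\langle t\rangle$, and the section $b(T)=(T,p_t(T))$. The graph $q\Pi b(T)$ is obtained from $\lambda_{A,t}(T)$ by attaching a loop $t$ at the marked point. So $q\Pi b$ factors through a complex of dimension $d-1$, and $q\Pi bW=0$. As $K$ has no simplices of dimension $d+1$, Lemma~\ref{lem:homotopy} gives
$$W=qhb\,\partial W.$$

It remains to check that all the maps making up $qhb$ preserve shadows. This is clear for $q\Pi b$. With $p=p_t(T)$, the subtree $D_A$ is $T_A$, and $D_{\langle t\rangle}$ contains the ray $[p,t^\infty)$. Their union $T_A\cup[p,t^\infty)$ is a subtree of the wedge which embeds in $T$, by the definition of $p$. It therefore embeds in every intermediate tree $T(\Xi)$. So $T(\Xi)$ has the same minimal $A$--subtree as $T$, and the same projection of $t^\infty$.
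\end{proof}

We record one more consequence of Lemma~\ref{lem:homotopy}. Let $o\in K_1$ be a rose, and $b$ an order preserving section. Since $\Pi$ is constant for $h_o$, every top chain satisfies $W=qh_ob\,\partial W$. A rose of the form $q\Phi^\circ_r(z)$ equals $q\Phi^+_r(z)$, being minimal, and each $\Phi_r^-(z)$ equals some $\Phi_{r'}^+(z)$. Hence:
\begin{equation}\label{eq:roses}
\begin{minipage}{0.85\textwidth}
every rose in $\supp W$ is either $q(o)$, or $q\Phi_r^+(bT)$ for some $r$ and some vertex $T$ of $\supp\partial W$.
\end{minipage}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:out}]
Put $V=\|\partial W\|$. Each connected component of $\supp\partial W$ carries a cycle, and $W$ is the sum of the fillings of these cycles. So we may assume that $\supp\partial W$ is connected and nonempty. It then has diameter at most $V$, and at most $dV$ vertices.

Choose a rose $o\in K_1$ with $q(o)$ below a vertex of $\supp\partial W$. Define $b$ by three ends whose median in $o$ is the marked vertex, so that $bq(o)=o$. By Lemma~\ref{lem:size}(1), $|bT|_o\leq e^{CV}$ for every vertex $T$ of $\supp\partial W$. By Lemma~\ref{lem:size}(3) and \eqref{eq:roses}, there is a set of at most $CV^2$ splittings such that every rose in $\supp W$ has a petal defining one of them.

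Fix a splitting defined by a petal. Write it as $F=A*\langle t\rangle$, with vertex group $A$ and stable letter $t$. A rose $R$ with this petal is the union of the translates of the Cayley tree $R_A$ and of one further edge, which joins $p_t(R)$ to $t\,p_{t^{-1}}(R)$. An equivariant isomorphism between two $A$--trees is unique when it exists, as $A$ is nonabelian. So $R$ is determined by the pair
$$\big(\lambda_{A,t}(R),\ \lambda_{A,t^{-1}}(R)\big).$$
By Lemma~\ref{lem:shadow}, each coordinate takes at most $dV$ values on $\supp W$.

Thus $\supp W$ contains at most $CV^4$ roses, and Lemma~\ref{lem:mult} gives $\|W\|\leq CV^5$.
\end{proof}

\section{Filling below the rank in $\Aut(F_n)$}\label{sec:aut}

Here the marked point may travel exponentially far while the underlying tree stays fixed, so the count of splittings does not carry over. We work instead in the fibers over $K$.

For a simplex $\sigma$ of $K$ let $T_\sigma$ be its largest tree. Form a cell complex $\U$ from the products $\sigma\times T_\sigma$, by mapping $\sigma'\times T_\sigma$ onto $\sigma'\times T_{\sigma'}$ through the unique collapse, for each face $\sigma'$ of $\sigma$. Its cells are the products $\sigma\times c$, with $c$ a vertex or an edge of $T_\sigma$. This iterated mapping cylinder of trees is homotopy equivalent to $K$, through the projection $q\colon\U\to K$. So $\U$ is contractible. It has dimension $d+1=2n-2$, and $\Aut(F)$ acts on it properly and cocompactly.

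\begin{thm}\label{thm:aut}
Every $(d+1)$--chain $W$ of $\U$ satisfies $\|W\|\leq C\|\partial W\|^4$.
\end{thm}

\begin{proof}
Put $Z=\partial W$ and $V=\|Z\|$. Write $W=\sum_\beta\beta\times W_\beta$, where $\beta$ runs over the $d$--simplices of $K$ and $W_\beta$ is a $1$--chain in $T_\beta$. The coefficient of $\beta\times p$ in $Z$ is $\pm\partial W_\beta(p)$, so $\sum_\beta\|\partial W_\beta\|\leq V$. In a tree, every coefficient of $W_\beta$ has absolute value at most $\|\partial W_\beta\|$. It therefore suffices to show that each $\supp W_\beta$ has at most $CV^3$ edges.

Fix $\beta$, with largest tree $T$ and least tree $R$, a rose. Identify the edges of $R$ with the edges of $T$ that survive in $R$, and call such an edge $\epsilon$ \emph{active} if $W_\beta(\epsilon)\neq0$. A fiber of $T\to R$ that contains an edge of $\supp W_\beta$ must meet an active edge or $\supp\partial W_\beta$. The fibers are bounded, so we need only show that there are at most $CV^3$ active edges.

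\Step{1} \emph{Slicing at an active edge.} Let $\epsilon$ be active. A function $u$ from the vertices of $\U$ to $\{0,1\}$ \emph{detects} $\epsilon$ if, for $p\in\supp\partial W_\beta$, we have $u(T,p)=1$ exactly when $p$ lies on a fixed side of $\epsilon$. A \emph{$u$--cell} is a closed $d$--cell of $\supp Z$ on whose vertices $u$ is not constant.

Give each cell $\sigma\times c$ a preferred vertex $(T_\sigma,p)$ with $p\in c$. Let $Z_u$ be the part of $Z$ on the cells whose preferred vertex has $u=1$, and put $B_u=qZ_u$. This is a top chain of $K$. Since $Z$ is a cycle, $\partial Z_u$ is carried by the $u$--cells. Summing $\partial W_\beta$ over one side of $\epsilon$ gives $\pm W_\beta(\epsilon)$. So, when $u$ detects $\epsilon$:
\begin{equation}\label{eq:slice}
\begin{minipage}{0.85\textwidth}
$R$ is a vertex of $\supp B_u$, and every vertex of the nonempty complex $\supp\partial B_u$ lies in the projection of a $u$--cell.
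\end{minipage}
\end{equation}

\Step{2} \emph{The active edges lie in at most $CV^2$ subtrees of $R$, each of which is an edge or a component of the complement of a petal.}

For each vertex $z=(T',p')$ of $\U$ choose three ends whose median in $T'$ is $p'$, none of them fixed by a nontrivial element of $F$. Let $m_z(M)$ be their median in an arbitrary $F$--tree $M$. For a closed cell $\gamma=\sigma\times c$, let $I(\gamma,M)$ be the convex hull of the points $m_z(M)$, with $z$ a vertex of $\gamma$. Each $m_z(T_\sigma)$ lies in a fiber of a collapse that meets $c$. Hence $I(\gamma,T')$ has bounded diameter for every vertex $T'$ of $\sigma$.

Let $\epsilon$ be active, and let $u(z)$ record the side of $\epsilon$ containing $m_z(R)$. Then $u$ detects $\epsilon$, and $\epsilon\subset I(\gamma,R)$ for every $u$--cell $\gamma$. By \eqref{eq:slice} there is a $u$--cell $\gamma_1$. We will find a $u$--cell $\gamma_2$ such that
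$$J=I(\gamma_1,R)\cap I(\gamma_2,R)$$
contains at most $C$ edges of some petal. This proves Step~2, since there are at most $V^2$ pairs $(\gamma_1,\gamma_2)$, and removing those edges cuts $J$ into boundedly many subtrees.

Choose a rose $o\in K_1$ below a vertex of $\gamma_1$. Then $I(\gamma_1,q(o))$ lies a bounded distance from the marked vertex of $o$. Apply \eqref{eq:roses} to $B_u$, with any section $b$. If $R=q(o)$, take $\gamma_2=\gamma_1$. Otherwise $R=q\Phi_r^+(bT_2)$, where $T_2$ is a vertex of the projection of a $u$--cell $\gamma_2$. Let $M$ be the minimal subtree of $T_2(\Xi_r^+)$. It is a subdivision of $R$, with $\nu$ orbits of edges, say, and it comes with a simplicial map $f\colon M\to T_2$. We make two observations.

First, \emph{$I(\gamma_1,M)$ is covered by boundedly many pieces $E_v$.} Consider the three ends attached to a vertex $z$ of $\gamma_1$. They determine three ends of the tree $S$ of Section~\ref{sec:fold}. If their median in the Cayley tree of $o$ is $g$, then their median $v$ in $S$ is $g$ or some $g\langle a_i\rangle$. So $v$ is a bounded distance from $1$ in $S$. Each component of $T_2(\Xi_r^+)\setminus E_v$ lies in the pieces of a single branch of $S$ at $v$, and the three ends belong to different branches. Hence no component contains two of them, and $m_z(M)\in E_v$. The pieces indexed by a subtree of $S$ have convex union, and the observation follows.

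Second, \emph{$f(I(\gamma_2,M))$ has diameter at most $C\nu$.} We use the bounded cancellation lemma \cite[Lemma~3.1]{BFH}: the image under $f$ of a geodesic of $M$, finite or infinite, lies in the $\nu$--neighborhood of the geodesic with the corresponding endpoints. Applied to three lines, it shows that $f(m_z(M))$ is within $\nu$ of $m_z(T_2)$. Applied again, it places $f(I(\gamma_2,M))$ within $2\nu$ of the bounded set $I(\gamma_2,T_2)$.

The map $f$ is isometric on each piece. So $J$, viewed in $M$, is a union of boundedly many segments of length at most $C\nu$. The edges of some petal of $R$ have length at least $\nu/n$ in $M$. At most $C$ of them lie in $J$, as required.

\Step{3} \emph{A component of the complement of a petal contains at most $CV$ active edges.}

Such a component is the minimal subtree $R_A$ of a free factor, with $F=A*\langle t\rangle$. Its vertices are all branch points, since $n\geq3$. For any $T'\in K$, we measure distances in $T'_A$ after erasing its vertices of valence two. Collapses do not increase these distances, and their fibers have bounded diameter.

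For each vertex $z=(T',p')$ of $\U$, project $p'$ to $T'_A$ and choose a nearest branch point of $T'_A$. Choose three ends in $\partial A$ with this median, and let $m_z^A(T'')\in T''_A$ be their median in another tree $T''$. As in Step~2, working first in $T_\sigma$ and then collapsing gives:
\begin{equation}\label{eq:near}
\begin{minipage}{0.85\textwidth}
if $z$ is a vertex of $\sigma\times c$ and $T'$ is a vertex of $\sigma$, then $m_z^A(T')$ is within $C_0$ of the projection to $T'_A$ of the image of $c$.
\end{minipage}
\end{equation}
Here $C_0$ depends only on $n$, and we take it large enough that any two of the points $m^A_z(T')$, for the same cell, are also within $C_0$ of each other.

We claim that every active edge $\epsilon\subset R_A$ is within $C_0$ of a point $m^A_z(R)$ with $z$ a vertex of $\supp Z$. There are at most $CV$ such points, so the claim proves Step~3.

Suppose that it fails for $\epsilon$, and let $u(z)$ record the side of $\epsilon$ containing $m_z^A(R)$. A vertex of $R$ lies on the same side of $\epsilon$ as its projection to $R_A$. So \eqref{eq:near}, applied to the cells $\beta\times p$ of $\supp Z$, shows that $u$ detects $\epsilon$. By \eqref{eq:slice} and Lemma~\ref{lem:shadow}, there are a $u$--cell $\gamma$ and a vertex $T'$ of its projection with $\lambda_{A,t}(T')=\lambda_{A,t}(R)$. In particular $T'_A$ is a subdivision of $R_A$. Hence the points $m_z^A(R)$, for $z$ a vertex of $\gamma$, are within $C_0$ of each other. Two of them lie on opposite sides of $\epsilon$, so $\epsilon$ is within $C_0$ of both. This is a contradiction.

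\medskip

Steps 2 and 3 show that there are at most $CV^3$ active edges, which completes the proof.
\end{proof}

With Section~\ref{sec:filling} applied to $\U$, this gives the estimates for $\Aut(F_n)$ stated in the introduction.

\end{document}
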